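\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sym}{Sym}
\def\GL{\mathsf{GL}}
\def\SL{\mathsf{SL}}
\def\SO{\mathsf{SO}}
\def\Sp{\mathsf{Sp}}
\def\Gtwo{\mathsf{G}_2}
\def\bC{\mathbb{C}}
\def\bF{\mathbb{F}}
\def\bH{\mathbb{H}}
\def\bZ{\mathbb{Z}}
\def\cC{\mathcal{C}}
\def\cH{\mathcal{H}}
\def\cM{\mathcal{M}}
\def\cO{\mathcal{O}}
\def\cS{\mathcal{S}}
\def\fa{\mathfrak{a}}
\def\fc{\mathfrak{c}}
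\def\fg{\mathfrak{g}}
\def\fl{\mathfrak{l}}
\def\fm{\mathfrak{m}}
\def\fz{\mathfrak{z}}
\def\fsl{\mathfrak{sl}}

\begin{document}

\title[Components of moduli of cyclic Higgs bundles]{Connected components of moduli spaces of cyclic Higgs bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a complete set of invariants for the connected components of the moduli space of Higgs pairs attached to a Vinberg pair of arbitrary order. Apart from two cases in genus two, every component is irreducible, and it is determined by a grading and by the isotopy class of a smooth section of a bundle of prehomogeneous spaces. For classical groups this isotopy class is detected by homology. We deduce that cyclic $\GL_n$-Higgs bundles with fixed ranks and degrees form an irreducible moduli space, and we count components for the quaternionic gradings.
\end{abstract}

\maketitle

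\section{Introduction}

In this article we find a complete set of invariants for the connected components of the moduli spaces of cyclic Higgs bundles on a compact Riemann surface (Theorem \ref{thm:main}). The result covers all simple complex groups and automorphisms of any finite order $m\geq2$, apart from two cases in genus two. We then count components in two families. Cyclic $\GL_n$-Higgs bundles with fixed ranks and degrees form an irreducible moduli space (Theorem \ref{thm:GL}). For the quaternionic grading of a simply connected group not of type $A$ or $C$, each possible degree other than the lowest contributes one component, except that for $\Gtwo$ it contributes two (Theorem \ref{thm:quat}).

Cyclic Higgs bundles go back to Simpson \cite{Si2}, and Baraglia related them to the affine Toda equations \cite{Ba}. Garc\'ia-Prada and Ramanan \cite{GR} described them as Higgs pairs for the representations studied by Vinberg \cite{Vi}; see \cite{GP} for a survey. For $m=2$ the moduli spaces are the character varieties of real groups. Following Hitchin \cite{Hi}, their components have been studied group by group through the minima of a proper function, see for instance \cite{BGG,BGGH}, and a general source of extra components was found in \cite{BCGGO}. For $m\geq 3$, Garc\'ia-Prada and Gonz\'alez \cite{GG} defined and bounded a Toledo invariant and described an extremal locus. Bronstein, Davalo and Li \cite{BDL} treated the opposite extremal locus of the quaternionic gradings, and Lee and Pe\'on-Nieto \cite{LP} gave spectral data for $\GL_n$. To our knowledge there was no general description of the components, and for $m\geq3$ connectedness was not known even for $\GL_n$.

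The proof has three steps. We first show that the moduli stack is locally irreducible. As in Simpson's treatment of complex groups \cite{Si1} we pass to a quadratic cone, which we analyse with Gauss sums. Next we attach to each component a canonical family of fixed points of the $\bC^*$-action. No stability or coprimality assumption is needed here. Finally we show that the Higgs field of a general fixed point is generically in the open orbit of a prehomogeneous space, after which the deformation problem becomes topological. The last two steps use an Euler characteristic estimate of the kind introduced in \cite{BGG,AGS}.

We do not give a numerical criterion for which values of the invariants occur for an arbitrary Vinberg pair. We settle that question only in the two families above.

Section \ref{sec:setup} fixes the notation. The three steps are carried out in Sections \ref{sec:irr}, \ref{sec:min} and \ref{sec:class}, the last of which also treats the classical groups. Sections \ref{sec:GL} and \ref{sec:quat} contain the applications.

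\section{Recollection on Higgs pairs for cyclic gradings}\label{sec:setup}

We collect the standard facts that we need. They can be found in \cite{Sc,GR,GP}.

\subsection{The moduli spaces}
Let $C$ be a compact Riemann surface of genus $g\geq 2$ with canonical bundle $K$. Let $G$ be a connected complex reductive group and $\theta$ an automorphism of order $m\geq 2$ acting trivially on the centre of $\fg$. Write $\fg=\bigoplus_{j\in\bZ/m}\fg_j$, where $\theta$ acts on $\fg_j$ by $e^{2\pi ij/m}$, and let $G_0$ be the connected subgroup with Lie algebra $\fg_0$. We fix the trace form $\langle\,,\rangle$ of a faithful $\theta$-stable representation. Unless stated otherwise we assume
\begin{equation}\label{star}\tag{$*$}
[\fg,\fg]\text{ is simple, and } (g,[\fg,\fg],m)\neq(2,\fsl_2,2),\ (2,\fsl_3,6).
\end{equation}

\begin{definition}
A \emph{Higgs pair} $(E,\varphi)$ consists of a holomorphic $G_0$-bundle $E$ and a section $\varphi\in H^0(E(\fg_1)\otimes K)$. It is \emph{semistable}, resp.\ \emph{polystable}, if the Higgs vector bundle $(E(\fg),\ad\varphi)$ is.
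\end{definition}

The stack $\cM$ of semistable pairs has a good moduli space $M$. Both are of finite type once the topological type of $E$ is fixed, and the closed points of $\cM$ are the polystable pairs. The map from $M$ to the moduli space of $G$-Higgs bundles is finite. Hence, for the action $t\cdot(E,\varphi)=(E,t\varphi)$ of $\bC^*$, the space $M$ is covered by invariant affine open sets and every point has a limit as $t\to0$.

\subsection{Deformations}
Given a pair, put
\[\cC_j=\big[E(\fg_j)\xrightarrow{\ad\varphi}E(\fg_{j+1})\otimes K\big],\qquad \fa_j=\bH^0(\cC_j),\qquad N_j=\bH^1(\cC_j).\]
The graded Lie algebra $\fa=\bigoplus\fa_j$ acts on $N=\bigoplus N_j$. Serre duality gives $\bH^2(\cC_0)=\fa_{-1}^*$ and a symplectic form $\omega$ on $N$ which pairs $N_j$ with $N_{-1-j}$. The base of the miniversal deformation is the zero scheme of a formal map $N_0\to\fa_{-1}^*$ without constant or linear term. Its quadratic term $\mu$ is the cup product \cite{GM}, whose components are, up to sign,
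\[\mu_z(v)=\tfrac12\,\omega(zv,v),\qquad z\in\fa_{-1}.\]
If the pair is polystable, evaluation at a point of $C$ identifies $\fa$ with the Lie algebra of a $\theta$-stable reductive subgroup of $G$.

\subsection{Hodge pairs}
Let $\zeta\in\fg_0$ be a rational cocharacter of $G_0$. We denote by $\fg_{j,k}$ the $k$-eigenspace of $\ad\zeta$ on $\fg_j$ and by $L$ the centralizer of $\zeta$ in $G_0$, and we put $V=\fg_{1,1}$.

\begin{definition}
A \emph{Hodge pair of type $\zeta$} is an $L$-bundle $E$ with a section $\varphi\in H^0(E(V)\otimes K)$. The stack of those Hodge pairs which are semistable as Higgs pairs is denoted by $\cS_\zeta$. Its connected components are called \emph{Hodge components}.
\end{definition}

The sum $\bigoplus_{k\in\bZ}\fg_{k,k}$ is the Lie algebra of a connected reductive group $H$, the identity component of the fixed group of $\theta\circ\Ad\exp(-2\pi i\zeta/m)$. Reducing its $\bZ$-grading modulo a large integer, we can view Hodge pairs as Higgs pairs for $H$. Then $\cS_\zeta$ is the union of those components of the semistable stack for $H$ on which all $H$-isotypic summands of $E(\fg)$ have degree zero. Its closed points are polystable for $G$. By Vinberg's theorem $L$ has finitely many orbits on $V$. We denote the open orbit by $\Omega$ and the stabilizer of one of its points by $S$.

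For a Hodge pair, $\cC_0$ is the direct sum of the complexes
\[\cC_{0,k}=\big[E(\fg_{0,k})\to E(\fg_{1,k+1})\otimes K\big],\qquad k\in\mathbb Q.\]
The following estimate is a form of results in \cite{BGG} and \cite[Proposition 4.5]{AGS}.

\begin{lemma}\label{lem:chi}
For a semistable Hodge pair, the cokernel $R_k$ of $\cC_{0,k}$ satisfies $\chi(R_k/\mathrm{torsion})\geq(g-1)\rk R_k$. Moreover the following are equivalent: $\bH^1(\cC_{0,k})=0$; $\chi(\cC_{0,k})=0$; the differential of $\cC_{0,k}$ is an isomorphism.
\end{lemma}

\begin{proof}
The Higgs bundle $E(\fg)$ is semistable of degree zero. The kernel of $\cC_{0,k}$ is a Higgs subsheaf, so $\chi(\ker)\leq(1-g)\rk(\ker)$. The bundle $(R_k/\mathrm{torsion})\otimes K^{-1}$ is a Higgs quotient, so it has degree $\geq0$. This gives the first claim. It follows that $\chi(\cC_{0,k})=\chi(\ker)-\chi(R_k)\leq0$, with equality only if kernel and cokernel vanish. Finally $\bH^1=0$ implies $\chi\geq0$.
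\end{proof}

\section{Irreducibility of the connected components}\label{sec:irr}

\begin{theorem}\label{thm:irr}
Assume either \eqref{star}, or that $\fg$ is reductive and $\fg_{-1}$ consists of nilpotent elements. Then every connected component of $\cM$ is reduced and irreducible. In particular the connected components of $M$ are irreducible, and Hodge components are reduced and irreducible.
\end{theorem}

We use a standard counting argument.

\begin{lemma}\label{lem:gauss}
Let $\mu\colon N_0\to W^*$ be a homogeneous quadratic map of complex vector spaces. Suppose that $W\setminus\{0\}$ is a finite union of constructible sets $T$ such that $\rk\mu_z>2\dim T$ for $z\in T$. Then $\mu^{-1}(0)$ is irreducible of codimension $\dim W$.
\end{lemma}

\begin{proof}
Put $n=\dim N_0$ and $w=\dim W$. By assumption the nonzero $z$ with $\rk\mu_z=r$ form a set of dimension $<r/2$. After spreading out and specializing, we may work over finite fields $\bF_q$ of odd characteristic. For a nontrivial additive character $\psi$ we have
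\[\#\mu^{-1}(0)(\bF_q)=q^{-w}\sum_z\sum_v\psi(\mu_z(v))=q^{n-w}\big(1+O(q^{-1/2})\big),\]
because the Gauss sum of a form of rank $r$ has modulus $q^{n-r/2}$. Every component of $\mu^{-1}(0)$ has dimension $\geq n-w$, so the claim follows from the Lang--Weil estimate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:irr}]
Fix a polystable pair. We will show that the scheme $Q=\mu^{-1}(0)\subset N_0$ is integral of codimension $\dim\fa_{-1}$. The components of $\mu$ then form a regular sequence, so $Q$ is the tangent cone of the miniversal deformation, and the deformation ring is a domain. Thus at each closed point $\cM$ is reduced and has only one irreducible component. This proves the theorem, since every non-empty closed substack contains a closed point.

The trivial Higgs bundle $\fa\otimes\cO$ is a graded direct summand of $E(\fg)$. Its orthogonal complement $E'$ has $\bH^0=\bH^2=0$, so a Higgs direct summand of $E'$ of rank $r$ has $\dim\bH^1=(2g-2)r$. Choosing dual bases of $H^1(\cO)$ and $H^0(K)$ and identifying $\fa_{-1}^*$ with $\fa_1$, we get
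\begin{equation}\label{eq:mu}
N_0=\fa_0^{\oplus g}\oplus\fa_1^{\oplus g}\oplus N_0',\qquad \mu(x,y,w)=\sum_{i=1}^g[x_i,y_i]+\mu(w),
\end{equation}
where $N'=\bH^1(E')$.

\emph{Step 1 (The rank estimate).}
Let $0\neq z\in\fa_{-1}$ have semisimple part $s\in\fa_{-1}$, and let $\fl$ be the centralizer of $s$ in $\fg$. Put
\[k=\dim[\fa_0,z],\qquad k_s=\dim[\fa_0,s]\leq k,\qquad \ell=\dim[\fg_0,s].\]
An invertible operator of degree $-1$ identifies all $m$ pieces of a graded space. Therefore $[s,E']$ has rank $m(\ell-k_s)$. As $z$ is invertible on $\bH^1([s,E'])$, the rank of $\mu_z$ on $N_0'$ is at least $(2g-2)(\ell-k_s)$. On the first two summands of \eqref{eq:mu} its rank is $2gk$. Hence
\[\tfrac12\rk\mu_z\geq k+(g-1)(\ell+k-k_s).\]

By \cite{Vi}, $s$ is conjugate into a fixed Cartan subspace of $\fa_{-1}$. On this subspace only finitely many centralizers $\fl$ occur, and for each of them the nilpotent part of $z$ lies in one of finitely many orbits. This covers $\fa_{-1}\setminus\{0\}$ by finitely many constructible sets $T$ on which $k,k_s,\ell$ are constant. We have $\dim T\leq k+\dim\fc$, where $\fc$ is the span of those elements of the Cartan subspace whose centralizer is $\fl$. So Lemma \ref{lem:gauss} applies once we know that
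\begin{equation}\label{eq:need}
(g-1)(\ell+k-k_s)>\dim\fc.
\end{equation}
If $s=0$ this holds because $k>0$, by the graded Jacobson--Morozov theorem. Under the second assumption of the theorem there is no other case.

Let $s\neq0$. The $m\ell$ weights of $\fc$ on $[s,\fg]$, counted with multiplicity, are nonzero and stable under multiplication by $m$-th roots of unity. They span $\fc^*$, because $\fg_{-1}$ contains no nonzero central element. Hence $\dim\fc\leq\ell$, and \eqref{eq:need} can only fail if $g=2$ and $\dim\fc=\ell$.

In that case the weights have multiplicity one and lie on $\ell$ independent lines. Then $[\fl,\fl]$ centralizes $[s,\fg]$, so it is a proper ideal of $[\fg,\fg]$ and vanishes. Thus $\fl$ is a Cartan subalgebra and the weights correspond bijectively to the roots. Roots from different lines cannot add up to a root, so $\ell=1$. We have identified the roots additively with the $m$-th roots of unity. Two unit complex numbers add up to a third only if their angle is $2\pi/3$, so non-orthogonal roots differ by a factor which is a sixth root of unity. As the root system is irreducible, there are at most six roots. This leaves $(\fsl_2,2)$ and $(\fsl_3,6)$, which are excluded by \eqref{star}.

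\emph{Step 2 (A smooth point).}
We now know that $Q$ is an irreducible complete intersection. To see that it is reduced it suffices to find one point of $Q$ at which $d\mu$ is surjective.

Choose $x^\circ\in\fa_0^{\oplus g}$ whose entries lie in no proper algebraic subalgebra of $\fa_0$. This is possible since $g\geq2$. If $z\in\fa_{-1}$ commutes with these entries, then $k=k_s=0$. So $s$ is central in $\fa$ and the nilpotent part of $z$ vanishes. Let $\fz$ be the intersection of $\fa_{-1}$ with the centre of $\fa$. We have shown that the map $(x,y)\mapsto\sum[x_i,y_i]$, which takes values in $\fz^\perp$, is a submersion to $\fz^\perp$ at $(x^\circ,0)$.

Let $\bC\chi_j\subset\fz^*$ be the lines containing a nonzero weight of $\fz$ on $E'$, and let $E'_j$ be the sum of the weight spaces for the nonzero weights on $\bC\chi_j$. The $\chi_j$ span $\fz^*$, and the $E_j'$ are graded and mutually orthogonal. On $E'_j$ an element $z\in\fz$ acts as $\chi_j(z)$ times a fixed invertible operator. So if $w=\sum w_j$, with $w_j$ in the degree zero part of $\bH^1(E_j')$, then
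\[\mu_z(w)=\sum_j\chi_j(z)\,q_j(w_j)\qquad(z\in\fz),\]
where $q_j$ is a non-degenerate quadratic form in at least $2g-2\geq2$ variables. Take all $w_j$ nonzero, isotropic and small. Then $\mu(w)$ is a small element of $\fz^\perp$, so we can solve $\sum[x_i,y_i]=-\mu(w)$ near $(x^\circ,0)$. At $(x,y,w)\in Q$ the differential $d\mu$ is surjective.
\end{proof}

\begin{remark}
The two exceptions in \eqref{star} are necessary. For the involution of $\fsl_2$ and the twisted Coxeter automorphism of $\fsl_3$, the group $G_0=\bC^*$ acts on $\fg_1=\bC^2$ with weights of opposite signs. Let $g=2$ and $\deg E=0$. The pairs with $E$ general depend on $2+1+1$ parameters and those with $E$ trivial on $2+2$. This gives two irreducible components that meet. For $\fsl_2$ compare \cite{MW}.
\end{remark}

\section{Minimal Hodge pairs}\label{sec:min}

\begin{definition}
A semistable Hodge pair is \emph{minimal} if $\ad\varphi\colon E(\fg_{0,k})\to E(\fg_{1,k+1})\otimes K$ is an isomorphism for all $k>0$.
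\end{definition}

For $m=2$ and at smooth points this is the familiar criterion for a local minimum of Hitchin's function \cite{BGG}. By Lemma \ref{lem:chi} it is a numerical condition, so we can speak of minimal Hodge components.

\begin{theorem}\label{thm:min}
Let $M^\circ$ be a connected component of $M$.
\begin{enumerate}
\item Some minimal Hodge component maps to $M^\circ$.
\item The images of all minimal Hodge components mapping to $M^\circ$ have a common point.
\item Among them there is exactly one, up to conjugation by $G_0$, for which $\langle\zeta,\zeta\rangle$ is least.
\end{enumerate}
\end{theorem}

We call the component in (3) the \emph{canonical Hodge component} of $M^\circ$.

\begin{proof}
For a polystable pair $x=(E,\varphi)$ which is a fixed point in $M$, let
\[\hat A=\{(a,t)\in\Aut(E)\times\bC^*\mid t\Ad(a)\varphi=\varphi\}.\]
This is a reductive extension of $\bC^*$ by $A=\Aut(x)$, and it acts on $Q\subset N_0$. To make $x$ into a Hodge pair is the same as to give a rational cocharacter $t\mapsto(t^{-\zeta},t)$ of $\hat A$. This cocharacter has weight $-k$ on $\bH^1(\cC_{0,k})$. By Lemma \ref{lem:chi} the Hodge pair is minimal if and only if all weights on $N_0$ are $\geq0$.

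(1) Since $M^\circ$ is irreducible, it has an invariant affine open subset $U$ such that the points with limit in $U$ are dense. These points form a closed subset of $U$, so they are all of $U$. In other words, all weights of $\bC^*$ on $\cO(U)$ have the sign which makes limits exist. Let $x\in U$ be a fixed point and let $\hat\cO$ be its deformation ring. By \cite[Theorem 1.1 and Section 4]{AHR} we can choose $\hat\cO$ to be $\hat A$-equivariant, and $\hat\cO^A$ is the completed local ring of $U$ at $x$. Taking invariants is exact and $\operatorname{gr}\hat\cO=\bC[Q]$. So the weights on $\bC[Q]^A$ occur in $\cO(U)$, and every point of $Q/\!\!/A$ has a limit as $t\to0$.

Let $\hat A$ act on $Q\times\bC$, through $t$ on the second factor. We have just seen that for $v\in Q$ the orbit closure of $(v,1)$ meets $Q\times\{0\}$. By the Hilbert--Mumford criterion \cite[Theorem 1.4]{Ke} there is a cocharacter $\lambda$ of $\hat A$, lying over a positive power of $t$, such that $v$ is in the sum $N_0^{\lambda\geq0}$ of the non-negative weight spaces. The sets $\hat A^0\cdot N_0^{\lambda\geq0}$ are closed, and there are only countably many. As $Q$ is irreducible, one of them contains $Q$.

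In particular it contains the point $(x^\circ,0,0)$ from the proof of Theorem \ref{thm:irr}. So the parabolic subalgebra of $\fa_0$ defined by $\lambda$ is all of $\fa_0$. Therefore $\lambda$ is central in $\hat A^0$, and $Q\subset N_0^{\lambda\geq0}$. But $Q$ is reduced and defined by quadrics, so it lies in no hyperplane. Hence $N_0=N_0^{\lambda\geq0}$, and $\lambda$ makes $x$ a minimal pair.

(2) Let $Z$ be a minimal Hodge component mapping to $M^\circ$. Let $P\subset G_0$ be the parabolic subgroup with Lie algebra $\bigoplus_{k\leq0}\fg_{0,k}$, and put $W=\bigoplus_{k\leq1}\fg_{1,k}$. Consider the stack of $P$-bundles $E$ with a section $\varphi$ of $E(W)\otimes K$ whose associated graded pair lies in $Z$. As $t\to0$ the pair $(E,t\varphi)$ specializes to this graded pair, so we get a map to $\cM$. The quotient of the two deformation complexes is an iterated extension of the acyclic complexes $\cC_{0,k}$, $k>0$, so this map is \'etale.

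Thus the pairs whose limit lies in the image of $Z$ contain a dense open substack of the component of $\cM$ over $M^\circ$. Up to conjugation there are countably many $Z$, so these open substacks have a common point. Its limit $x$ is the required point.

(3) Take $x$ as in (2). The components in question are exactly those obtained from the structures of a minimal pair on $x$. Since $N_0\supset\fa_0\otimes H^1(\cO)$, the cocharacter defining such a structure is central in $\hat A^0$. These structures are therefore the rational points of a closed convex rational polyhedron in an affine space of central cocharacters. On this polyhedron the positive definite rational form $\langle\zeta,\zeta\rangle$ has a unique minimum, attained at a rational point.
\end{proof}

\begin{remark}
By (2), minimal components with disjoint images lie in different components of $M$. For example, let $2\zeta$ belong to a principal $\fsl_2$-triple and let $\theta=\Ad\exp(2\pi i\zeta/m)$. The uniformizing Hodge pair is minimal if and only if no exponent of $\fg$ is divisible by $m$. Its component then contains no pair with $\varphi=0$. This happens for the pair $(\SL_9/\mu_3,\Lambda^3\bC^9)$, which comes from $\mathsf E_8$ and $m=3$.
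\end{remark}

\section{Topological invariants of the components}\label{sec:class}

Fix $\zeta$ and let $V'\subset V$ be the union of $\Omega$ and the orbits of codimension one. These orbits are disjoint, smooth, connected hypersurfaces in $V'$, and all orbits are invariant under scaling.

\begin{definition}
A \emph{transverse pair} is a smooth $L$-bundle $E$ with a smooth section $\varphi$ of $E(V)\otimes K$ which takes values in $V'$ and meets $V'\setminus\Omega$ transversally and positively. We call the intersection points \emph{special}. Two transverse pairs are \emph{isotopic} if, up to isomorphism, they are joined by a smooth path of transverse pairs.
\end{definition}

Our main result is the following.

\begin{theorem}\label{thm:main}
The general member of a Hodge component is transverse, and two Hodge components of type $\zeta$ are equal if and only if their general members are isotopic.

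Consequently, under assumption \eqref{star}, a connected component of $M$ is determined by two invariants of its canonical Hodge component: the conjugacy class of $\zeta$, and the isotopy class of a general member.
\end{theorem}

\begin{proof}
The second statement follows from the first and Theorem \ref{thm:min}.

\emph{Step 1 (The open orbit).}
A Hodge component $Z$ is reduced and irreducible, and there are finitely many orbits. So there is an orbit $O$ such that every member of $Z$ takes values in $\overline O$, and a general member $(E,\varphi)$ is generically in $O$ and is a smooth point of $Z$. Every class in $\bH^1(\cC_{0,0})$ is then tangent to a curve in $Z$. Where $\varphi$ lies in $O$, the fibre of $R_0$ is the normal space of $O$. Hence the image of such a class under the surjection $\bH^1(\cC_{0,0})\to H^0(R_0)$ is a torsion section. So $R_0/\mathrm{torsion}$ has no sections, and Lemma \ref{lem:chi} gives $\rk R_0=0$. This means that $O=\Omega$.

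\emph{Step 2 (Transversality).}
Let $\cH$ be the stack of all Hodge pairs of type $\zeta$, semistable or not, which are generically in $\Omega$. It is smooth, because $\bH^2(\cC_{0,0})=H^1(R_0)=0$. The transverse pairs form an open substack, and we claim that it is dense.

Take a disc around each point where $\varphi\notin\Omega$, and on it replace $\varphi$ by $\varphi+v$ for a small general $v\in V$. This section is transverse. On a closed annulus at the boundary $\varphi$ takes values in $\Omega$, so the infinitesimal action $\fg_{0,0}\to V$ along $\varphi$ has a holomorphic right inverse. By the implicit function theorem $\varphi+v=a\cdot\varphi$ on the annulus, for a holomorphic map $a$ to $L$ close to the identity. Regluing $E$ by $a$ gives a nearby transverse pair.

The components of $\cH$ are irreducible, so in each of them the transverse locus is connected and the semistable locus is connected or empty. It remains to show that isotopic holomorphic pairs lie in the same component of $\cH$.

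\emph{Step 3 (From isotopies to deformations).}
Let $\varphi_s$, $s\in[0,1]$, be an isotopy between holomorphic transverse pairs. Along the path of each special point choose a coordinate $z$ and trivializations, holomorphic for $s=0,1$. Write
\[\varphi_s=c_s+a_sz+b_s\bar z+O(|z|^2).\]
Positivity means that the normal component of $a_s$ is larger in modulus than that of $b_s$. With a cutoff function of small support we can therefore remove $b_s\bar z$ near $z=0$, and replace the remainder there by the linear interpolation of the remainders for $s=0,1$. This creates no new special points and does not change $\varphi_0$ or $\varphi_1$. Now $\varphi_s$ is holomorphic near its special points.

Locally on $C\times[0,1]$ there are Dolbeault operators on $E$ which annihilate $\varphi_s$. Near the special points take the trivial operator, and elsewhere use that the infinitesimal action is surjective. The condition is affine, so these operators can be glued by a partition of unity, and for $s=0,1$ joined linearly to the given ones. This is a path in $\cH$.
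\end{proof}

\subsection{The classical groups}
Isotopy can be made more explicit under the following hypothesis.
\begin{itemize}
\item[(A)] Some central cocharacter of $L$ has weight $2$ on $V$, the group $\Pi=\pi_0(S)$ is an elementary abelian $2$-group, and $S\to\Pi$ splits.
\end{itemize}
This holds for every $\zeta$ if $G=\SO_n$ or $\Sp_{2n}$, if $G=\GL_n$ and $\theta$ is inner, and if $G=\SL_n$ and $\theta$ is outer. Indeed, $H$ is then a product of groups $\GL$, $\SO$ and $\Sp$, and in each factor twice a grading is given by a cocharacter. The reductive part of $S$ is the centralizer in $H$ of $\zeta$ and an $\fsl_2$-triple. In each factor it is a product of general linear, symplectic and orthogonal groups, possibly subject to $\det=1$. So $\Pi$ lifts to a group generated by products of commuting reflections.

Assume (A) and fix a square root of $K$. Twisting by it, we can regard $\varphi$ as a section of $E(V)$, and hence a transverse pair as a map $f\colon C\to Y=V'\times_LEL$. We replace $EL$ by a highly connected manifold. The complement of the hypersurfaces in $Y$ is a model of $BS$.

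Let $\Gamma\subset\Pi$ be the monodromy group of $f$ on the complement of the special points, and let $I\subset\Gamma$ be generated by the loops around these points. Remove from $Y$ the hypersurfaces that $f$ does not meet. The result has fundamental group $\Pi/I$, and $f$ lifts to the covering with fundamental group $\Gamma/I$. Choose a lift $\tilde f$, and remove from this covering the components of the hypersurfaces that $\tilde f$ does not meet. Call the result $Y_f$. For given $\zeta$ only finitely many such spaces occur.

The next result is in the spirit of Edmonds' classification of abelian group actions on surfaces \cite{Ed}.

\begin{proposition}\label{prop:ab}
Assume {\rm(A)}. A transverse pair $f'$ is isotopic to $f$ if and only if it has a lift to $Y_f$ which induces the same maps as $\tilde f$ on $H_1(C,\bZ)$ and $H_2(C,\bZ)$.

In particular, if $f$ meets every orbit of codimension one, then its isotopy class is determined by the topological type of the $L$-bundle.
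\end{proposition}

\begin{proof}
In the last situation $Y_f=Y$ is simply connected and $H_2(Y)=H_2(BL)$, so it is enough to prove the first statement. The condition is necessary, because isotopies lift.

For the converse denote the lifts again by $f,f'$. Let $D\subset Y_f$ be the union of the hypersurfaces and $U$ its complement, so that $\pi_1(U)=\Gamma$. The two maps meet each component of $D$ in the same positive number of points. After an isotopy they agree on discs $\Delta_1,\dots,\Delta_n$ around the special points. Let $\Sigma$ be the complement of the open discs and put $\mathsf H=H_1(\Sigma,\bF_2)$. Let $\mathsf B\subset\mathsf H$ be spanned by the boundary classes $b_i$. Let $\rho,\rho'\colon\mathsf H\to\Gamma$ be the monodromies, which are surjective, and put $m_i=\rho(b_i)=\rho'(b_i)$. There are two difference classes
\[\delta\in H^1(\Sigma,\partial\Sigma;\Gamma)=\mathsf H\otimes\Gamma,\qquad \epsilon=[f|_\Sigma-f'|_\Sigma]\in H_2(U,\bZ).\]
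It suffices to make both vanish. Indeed, if $\delta=0$, the only obstruction to a homotopy in $U$ relative to $\partial\Sigma$ lies in $H^2(\Sigma,\partial\Sigma;\pi_2U)=(\pi_2U)_\Gamma$, and it maps to $\epsilon$. The map $(\pi_2U)_\Gamma\to H_2(U)$ is injective because $S\to\Pi$ splits.

By assumption $\epsilon$ vanishes in $H_2(Y_f)$. The Gysin sequence $H_1(D)\to H_2(U)\to H_2(Y_f)$ shows that it is a sum of tori lying over loops in the components of $D$. Dragging one of the discs $f'(\Delta_i)$ around each loop is an isotopy which changes $\epsilon$ by these tori. So we may assume $\epsilon=0$.

For $a\in\Gamma^*=H^1(U,\bF_2)$ write $\delta_a\in\mathsf H$ for the corresponding component of $\delta$. Evaluating $a\cup a'$ on $\epsilon$ gives
\begin{equation}\label{eq:cup}
a(\rho(\delta_{a'}))+a'(\rho(\delta_a))+\delta_a\cdot\delta_{a'}=0\qquad(a,a'\in\Gamma^*).
\end{equation}
We now compose $f'$ with diffeomorphisms which fix the discs and are isotopic to the identity of $C$. This does not affect $\epsilon$. A Dehn twist about $\gamma\subset\Sigma$ adds $\gamma\otimes\rho'(\gamma)$ to $\delta$. Rotating $\Delta_i$, or pushing it along a simple closed curve, therefore allows us to add
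\[b_i\otimes m_i\qquad\text{or}\qquad\gamma\otimes m_i+b_i\otimes\rho'(\gamma)\quad(\gamma\in\mathsf H).\]

Since $\rho\equiv\rho'$ modulo $I$, the image of $\delta$ in $\mathsf H\otimes\Gamma/I$ lies in $\mathsf B\otimes\Gamma/I$. As $\rho'$ is surjective, moves of the second kind achieve $\delta\in\mathsf H\otimes I$. Now \eqref{eq:cup}, for $a$ vanishing on $I$, shows that $\delta=\sum\gamma_i\otimes m_i$ with $\rho(\gamma_i)\in I$. Pushing $\Delta_i$ along $\gamma_i$ achieves $\delta\in\mathsf B\otimes I$. Finally \eqref{eq:cup} says that $\delta$ is in the kernel of $\rho\wedge\mathrm{id}\colon\mathsf B\otimes I\to\Lambda^2I$. Since $\rho(\mathsf B)=I$, this kernel is spanned by the elements $b\otimes\rho(b)$, and hence by the $b_i\otimes m_i$ and $b_j\otimes m_i+b_i\otimes m_j$. So we can achieve $\delta=0$.
\end{proof}

\section{Irreducibility of the moduli space of cyclic $\GL_n$-Higgs bundles}\label{sec:GL}

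For an inner automorphism of $\GL_n$, a Higgs pair consists of vector bundles $E_i$ and maps $\varphi_i\colon E_i\to E_{i+1}\otimes K$, indexed by $i\in\bZ/m$. Let $M(\underline n,\underline d)$ be the moduli space for ranks $n_i>0$ and degrees $d_i$. With $n=\sum n_i$ and $d=\sum d_i$, the numbers
\[s_j=\sum_{l=1}^j\big(d_l-\tfrac dn\,n_l\big)\]
depend only on $j$ modulo $m$. Fix $i_0$ such that $s_{i_0}$ is least. Pairs with $\varphi_{i_0}=0$ are the same as holomorphic chains with terms $E_{i_0-l}\otimes K^{-l}$, $0\leq l<m$, and their semistability is that of chains for the parameter $\alpha_l=l(2g-2)$. By \cite[Theorem 4.1]{BGGH}, the coarse moduli space $M^{\mathrm{ch}}$ of these chains is irreducible whenever it is non-empty. The same theorem characterizes non-emptiness by explicit linear inequalities in the degrees.

Connectedness for $m=2$ is proved in \cite{BGGH}, so we assume $m\geq3$. Then \eqref{star} holds, because $m\leq n$.

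\begin{theorem}\label{thm:GL}
For $m\geq3$ the space $M(\underline n,\underline d)$ is non-empty if and only if $M^{\mathrm{ch}}$ is. In this case it is irreducible.
\end{theorem}

\begin{proof}
We first show that a general minimal pair has $\varphi_i=0$ for some $i$. By Theorem \ref{thm:main} its generic value $e$ lies in $\Omega$. So $\ad e\colon\fg_{0,k}\to\fg_{1,k+1}$ is injective for $k>0$ and surjective for $k\geq0$. Decompose $\bC^n$ into Jordan strings for $e$ whose vectors are homogeneous for both gradings. The $\bZ/m$-degrees along a string define an interval of $\bZ$ up to translation by $m$. We consider all intervals obtained in this way.

Suppose that two of them, $[a,b]$ and $[a',b']$, satisfy $a<a'\leq b<b'$. Let $(v_j)$ and $(v_j')$ be their strings, which may be the same string indexed differently. Let $k$ be the $\zeta$-weight of $v_b'$ minus that of $v_b$. Define two nonzero endomorphisms by
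\[v'_j\mapsto v_j\quad(a'\leq j\leq b),\qquad\qquad v'_{j+1}\mapsto v_j\quad(a'-1\leq j\leq b),\]
sending all other basis vectors to zero. Both commute with $e$. The first lies in $\fg_{0,-k}$, so $k\geq0$. The second lies in $\fg_{-1,-k-1}=\fg_{1,k+1}^*$ and annihilates the image of $\ad e$, so $k<0$. This is a contradiction.

Now let $[a,b]$ be an interval of maximal length. If $\varphi_b\neq0$, some interval $[a',b']$ contains $b$ and $b+1$, and maximality forces $a<a'$. We have just excluded this, so $\varphi_b=0$.

Next consider any semistable pair with $\varphi_i=0$. For $i-m<j<i$ the subbundle $E_{j+1}\oplus\dots\oplus E_i$ is invariant, so $s_i\leq s_j$. In particular $s_i=s_{i_0}$. If $i\neq i_0$, the invariant subbundle for $j\equiv i_0$ therefore has slope $d/n$, and the pair is S-equivalent to one with $\varphi_{i_0}=0$.

By Theorem \ref{thm:min}(1), every component of $M(\underline n,\underline d)$ thus meets the image of $M^{\mathrm{ch}}$. This image is connected, and Theorem \ref{thm:irr} finishes the proof.
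\end{proof}

\section{Application to the quaternionic gradings}\label{sec:quat}

Let $G$ be simple and simply connected, and not of type $A$ or $C$. Let $\beta$ be the highest root, $h$ its coroot and $\theta=\Ad\exp(2\pi ih/3)$. Then
\[\fg_0=\fm\oplus\bC h,\qquad\fg_1=F\oplus\fg_{-\beta},\]
where $\fm$ is semisimple and $F$ is the $1$-eigenspace of $\ad h$. We write $\varphi=(u,w)$ accordingly. The root $\beta$ is a fundamental weight, so the topological type of $E$ is given by $d=\deg E(\fg_\beta)$. This number is proportional to the Toledo invariant of \cite{GG}, and it satisfies $-(4g-4)\leq d\leq2g-2$. The locus where $d$ is least is described there by a Cayley correspondence. We treat all other degrees.

\begin{theorem}\label{thm:quat}
Let $-(4g-4)<d\leq2g-2$. If $G\neq\Gtwo$, the moduli space $M_d$ of pairs of degree $d$ is non-empty and irreducible. If $G=\Gtwo$, it has exactly two connected components.
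\end{theorem}

We recall some facts about the $\fm$-module $F$, see \cite{LM,BDFMR}. It is irreducible and symplectic, and it is the Freudenthal triple system of a cubic Jordan algebra $J$. We have $J=\bC$ exactly for $\Gtwo$. There is an irreducible invariant quartic $q$, and $\{q\neq0\}$ is the open $G_0$-orbit. Let $\nu\colon F\to\fm$ be the quadratic moment map. The nonzero vectors $u$ with $q(u)=0$ are of three kinds.
\begin{itemize}
\item Rank one: $u$ is a highest weight vector.
\item Rank two: $\nu(u)\neq0$ and $\nu(u)u=0$.
\item Rank three: these vectors form the smooth locus of $\{q=0\}$, which is a single orbit. There is a grading $\fm=J\oplus\mathfrak{str}(J)\oplus J$, given by an element $h_0$ with $h_0u=\frac12u$, such that the stabilizer is $\fm^u=\mathfrak{der}(J)\ltimes J_0$. Here $J_0$ is the traceless part of the copy of $J$ of weight one.
\end{itemize}

\begin{lemma}\label{lem:quat}
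If a minimal pair has $u\neq0$ and $w\neq0$, then $G=\Gtwo$ and $u$ is generically of rank three.
\end{lemma}

\begin{proof}
We work at a general point of $C$. Since $u$ and $w$ have $\zeta$-weight one, $\zeta=\zeta'-h/2$ with $\zeta'\in\fm$ and $\zeta'u=\frac32u$. In particular $q(u)=0$. The algebra $\fm^u$ commutes with $\varphi$, so by minimality it has no positive $\zeta'$-weight.

If $u$ has rank one, then $\fm^u$ contains the nilradical of the parabolic subalgebra $\mathfrak p$ stabilizing $\bC u$. By duality all weights on $\fm/\mathfrak p$ are $\geq0$. As $u$ generates $F$, all weights on $F$ are $\geq\frac32$. This is impossible, since $\zeta'$ has trace zero on $F$. If $u$ has rank two, then $\nu(u)\in\fm^u$ has weight $3$, which is also impossible. If $u$ has rank three, then $\zeta'-3h_0$ lies in $\fm^u$ and so has trace zero on $J_0$. The trace of $\zeta'$ on $J_0$ is therefore $3\dim J_0$, which forces $J_0=0$.
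\end{proof}

For $\Gtwo$ we have $G_0=\GL_2$, $\beta=\det$ and $F=\Sym^3\bC^2\otimes\det^{-1}$. We write elements of $F$ as cubics in $x,y$, and $q$ is the discriminant. Every $G$ under consideration contains $\Gtwo$, with the same $h$, and its quartic restricts to a nonzero multiple of the discriminant.

\begin{proof}[Proof of Theorem \ref{thm:quat}]
The closed substacks $\{u=0\}$ and $\{w=0\}$ of $\cM$ are $\cS_{-h/2}$ and $\cS_h$, and all their points are minimal. On the first $E(\fg_{-\beta})$ is invariant, so $d\geq0$. On the second $E(\fg_\beta)$ is invariant, so $d\leq0$.

\emph{Step 1 (The locus $u=0$).}
Let $0\leq d\leq2g-2$. Choose a $G_0$-bundle with $E(\fm)$ semistable and $E(\fg_\beta)=K(-D)$, for an effective divisor $D$ of degree $2g-2-d$, and let $w$ have divisor $D$. This is a semistable Higgs bundle for the subgroup with Lie algebra $\fsl_2\oplus\fm$, and hence for $G$.

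The group $S=\ker\beta$ is connected and simply connected. By Proposition \ref{prop:ab} the isotopy class of a transverse pair depends only on $d$, so there is exactly one Hodge component of type $-h/2$ and degree $d$. If $d=0$, the filtrations of $E(\fg)$ by $h$-weights have terms of degree zero. So a semistable pair with $u=0$ or $w=0$ is S-equivalent to $(E,0)$, and the two loci have the same image in $M_0$.

\emph{Step 2 (Existence for $d<0$).}
It is enough to construct a pair for $\Gtwo$. Let $\pi\colon C'\to C$ be a connected \'etale double cover with involution $\sigma$. Let $D$ be a reduced divisor on $C'$ of degree $d+4g-4>0$ which is disjoint from $\sigma D$. Since $2-\sigma$ is an isogeny of the Jacobian, there is a line bundle $\Lambda$ of degree $d$ and a section $a$ of $\Lambda^2\otimes\sigma^*\Lambda^{-1}\otimes K_{C'}$ with divisor $D$. The cubic $u=a\,x^3+\sigma^*a\,y^3$ descends to the rank two bundle $\pi_*\Lambda$, which has degree $d$.

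The weights of $x^3$ and $y^3$ are simple roots of a subgroup $\SL_3$, and both have degree $d<0$ on $C'$. So the pullback of our pair is a stable $\SL_3$-Higgs bundle, and the pair is semistable. Its discriminant is not identically zero, and the associated triple cover of $C$ is connected because it is totally ramified over $\pi(D)$. The covers of nearby transverse pairs are then connected too.

\emph{Step 3 (The case $G\neq\Gtwo$).}
Let $d<0$ and $\zeta=h$. A transverse pair has $8g-8+2d>0$ special points, the zeros of $q(u)$. The group $S$ is the centralizer of an $\fsl_2$-triple of Bala--Carter type $A_2$, so $\Pi=\bZ/2$ by \cite[Sections 6.1 and 8.4]{CM}. As $V'$ is simply connected, $\Pi$ is generated by a loop around $\{q=0\}$. We can take this loop in the space of binary cubics, where the stabilizer is the symmetric group $\mathfrak S_3$ and the monodromy is a transposition. Hence $S\to\Pi$ splits and (A) holds.

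By Step 2, Theorem \ref{thm:main} and Proposition \ref{prop:ab}, there is exactly one Hodge component of type $h$ and degree $d$. For any $d$, Lemma \ref{lem:quat} and Theorem \ref{thm:min} show that every component of $M_d$ meets $\{u=0\}\cup\{w=0\}$. We have seen that this locus is non-empty and connected. So $M_d$ is connected, and it is irreducible by Theorem \ref{thm:irr}.

\emph{Step 4 (The case $G=\Gtwo$).}
For $\zeta=h$ we have $S=\mathfrak S_3$, and a transverse pair defines a simply branched triple cover of $C$. Pairs with isomorphic covers are isotopic. Indeed, we can make them agree on discs around the special points. On the complement the two maps to $B\mathfrak S_3$ are homotopic. The centralizer of a transposition is generated by that transposition, so after rotating the discs they are homotopic relative to the boundary.

By \cite{BE,GK}, any two connected simply branched covers of $C$ which have the same degree and the same number of branch points, and are surjective on fundamental groups, differ by a diffeomorphism isotopic to the identity. Applying this in degrees three and two, we find at most two isotopy classes for each $d<0$, according to whether the triple cover is connected. The first class contains semistable pairs by Step 2. Together with Step 1 this gives one Hodge component for every $d$, which we call \emph{ordinary}.

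The remaining candidates are described by pairs of the form
\begin{equation}\label{eq:G2}
E=\Lambda\oplus K^{-1},\qquad u=xy^2+a\,x^3,\qquad a\in H^0(\Lambda^2K^2),\qquad w\in H^0(\Lambda^{-1}K^2),
\end{equation}
where $\deg\Lambda=d+2g-2$. Let $\alpha$ and $\gamma$ be the weights of $xy^2$ and $x^3$. Then $\deg E(\fg_\gamma)=2(d+3g-3)$.

First take a holomorphic transverse pair of type $h$ with disconnected cover. Then $u$ is the product of a linear and a quadratic factor. Their resultant vanishes nowhere, because its square divides the discriminant, whose zeros are simple. Completing the square gives \eqref{eq:G2} with $a\neq0$ and $w=0$. Conversely, every such pair for which $a$ has simple zeros is transverse with disconnected cover. The line bundle $E(\fg_\gamma)$ is invariant, so these pairs are unstable if $d>-(3g-3)$. If $d\leq-(3g-3)$ they are semistable: they reduce to the subgroup $\SO_4$ with roots $\pm\alpha,\pm\gamma$, and both rank one factors are semistable.

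Second, take a minimal pair with $u\neq0\neq w$. By Lemma \ref{lem:quat}, $L$ is the diagonal torus, $u$ is a multiple of $xy^2$, and $\zeta$ is the principal grading for the simple roots $\alpha$ and $-\beta$. Minimality for $k=3$ says that $u$ vanishes nowhere, and there is no other condition. So we get \eqref{eq:G2} with $a=0$ and $w\neq0$. These pairs form a connected family, parametrized by $\Sym^{2g-2-d}C$. The Higgs field is generically regular nilpotent, so stability is decided by the two fundamental weights. These are $2\alpha-\beta$, of degree $-(4g-4)-d<0$, and $-\gamma$. Hence the pairs are stable if $d>-(3g-3)$ and unstable if $d<-(3g-3)$.

If $d=-(3g-3)$, both families degenerate, under the coroot of $\gamma$ or its inverse, to the semistable pairs \eqref{eq:G2} with $a=w=0$. These pairs form a connected set.

Thus, for every $d$, the minimal pairs not yet accounted for lie in a single component of $M_d$. This component receives a minimal Hodge component whose image is disjoint from that of the ordinary one. For $d>-(3g-3)$ it consists of stable pairs with $u\neq0\neq w$. For $d\leq-(3g-3)$ it is a different component of the closed substack $\cS_h$. By Theorem \ref{thm:min}, $M_d$ has exactly two components.
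\end{proof}

\end{document}
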